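\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\hh}{\mathfrak{h}}

\begin{document}

\title[Strong convergence for interacting random matrices]{Strong convergence for convex multi-matrix models and lattice Yang--Mills theory}
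\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study operator norms of polynomials in large interacting random matrices. For Hermitian multi-matrix models whose polynomial potential has a uniformly convex trace, we prove strong convergence at every interaction strength. This follows from a uniform-in-time result for matrix diffusions with a dissipative polynomial drift, which need not be a gradient. The main step is a regularity theorem: contraction in $L^2$ alone forces the chaos expansion of the limiting free diffusion to decay faster than every power. We also prove strong convergence for $U(N)$ lattice Yang--Mills theory on $\Z^d$ at strong coupling, with no restriction on the growth of the volume, and show that its limit generates the reduced $C^*$-algebra of a free group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This work concerns the extreme eigenvalues of polynomials in interacting random matrices. The basic model is an $m$-tuple of Hermitian $N\times N$ matrices with law
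\begin{equation}\label{eq:gibbs}
\mu^N_V(dX)\propto \exp\big(-N\Tr V(X_1,\dots,X_m)\big)\,dX,
\end{equation}
where $V$ is a self-adjoint noncommutative polynomial. We view it as the equilibrium of a diffusion
\begin{equation}\label{eq:matrix}
X^N(t)=B^N(t)+\int_0^t b(X^N(r))\,dr,\qquad t\ge0.
\end{equation}
Here $B^N$ consists of $m$ independent Hermitian Brownian motions and $b$ is an $m$-tuple of self-adjoint polynomials. The law \eqref{eq:gibbs} corresponds to $b=-\frac12\mathcal DV$, where $\mathcal DV$ is the cyclic gradient, that is, the gradient of $\Tr V$. The large $N$ counterpart of \eqref{eq:matrix} is the free system
\begin{equation}\label{eq:free}
x(t)=S(t)+\int_0^t b(x(r))\,dr,\qquad t\ge0,
\end{equation}
driven by a free Brownian motion $S$. Random matrices $X^N$ are said to \emph{converge strongly} to a family $x$ in a $C^*$-algebra with a faithful trace $\tau$ if, for every noncommutative $*$-polynomial $P$,
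\[
\tfrac1N\Tr P(X^N)\to\tau(P(x))\quad\text{and}\quad \|P(X^N)\|\to\|P(x)\|\qquad\text{in probability}.
\]
The first limit describes the bulk of the spectrum. The second excludes even a single outlying eigenvalue.

For \emph{independent} matrices the theory is well developed. Voiculescu \cite{Voi} found the limit of traces for the Gaussian unitary ensemble (GUE), and Haagerup and Thorbj{\o}rnsen \cite{HT} proved strong convergence. Haar unitaries were treated in \cite{CM} and random permutations in \cite{BC}. See \cite{CGTV} for the polynomial method and \cite{vH} for a survey with applications to geometry and operator algebras.

For \emph{interacting} matrices, convergence of traces is known for small perturbations of the GUE \cite{GM} and under convexity assumptions; see e.g.\ \cite{Jek}. Results on norms need more. The closest earlier work is that of Guionnet and Shlyakhtenko \cite{GS09}, who used the free diffusions of \cite{BS01} to obtain convergence of norms and connectedness of spectra for $(c,M)$-convex potentials. Their hypothesis is a monotonicity inequality between operators, imposed before the trace is taken. It gives contraction in operator norm directly, and it is much more restrictive than convexity of $\Tr V$. Free transport \cite{GS14,DGS,JLS} gives information at the level of $C^*$-algebras under smallness or strengthened convexity conditions. In the same line, \cite{JNP} derives strong convergence from an expansion of transport maps, under additional bounds on the second derivative of the potential. For unitary models, and for lattice Yang--Mills theory in particular, the large $N$ results of \cite{CGM,GN,Cha,SZZ} concern traces.

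Our aim is to answer two questions which, to our knowledge, have remained open.
\begin{enumerate}[1.]
\item Is uniform convexity of $\Tr V$, with no further condition on the polynomial $V$, enough for strong convergence of \eqref{eq:gibbs}?
\item Does lattice Yang--Mills theory at strong coupling converge strongly, however fast the volume grows with $N$?
\end{enumerate}
The difficulty in the first question is that convexity controls only the Hilbert--Schmidt norm. That norm sees a single eigenvalue only after \eqref{eq:matrix} has run for a time of order $\log N$, whereas Gr\"onwall estimates in operator norm deteriorate exponentially in time.

Our first main result, Theorem \ref{thm:free}, is about the free system. Its Wigner chaos expansion decays faster than every power, uniformly in time, and hence it reaches equilibrium exponentially fast in operator norm. For the proof we rotate the noise towards a free copy, as in the Gaussian argument of Maurey and Pisier \cite{Pis}. Along a free direction, contraction in $L^2$ bounds the first derivative in \emph{operator norm}. This makes the $L^2$ estimates of all higher derivatives subcritical.

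The second main result answers the first question affirmatively (Theorem \ref{thm:strong} and Corollary \ref{cor:gibbs}). We insert the matrix noise into a truncated chaos expansion of the free solution. The resulting process solves \eqref{eq:matrix} up to an error that vanishes in the \emph{unnormalized} Hilbert--Schmidt norm. Synchronous coupling and dissipativity then keep it close to the true solution for all times, as in proofs of uniform propagation of chaos (see e.g.\ \cite{Mal,BW}).

The last main result, Theorem \ref{thm:YM}, answers the second question for an explicit range of couplings. Its proof uses a large $N$ version of L\"uscher's trivializing flow \cite{Lus}, in the spirit of the transport maps of \cite{GS14,BFG}. We invert the linearized loop equations in weighted $\ell^1$ norms as in \cite{CGM,GN}. The error is measured by a covariance with a local observable, which removes the dependence on the volume.

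\subsection{Organization}
Section \ref{sec:model} contains the setting and the standing assumption. Section \ref{sec:free} treats the free system, Section \ref{sec:strong} the convergence of the matrix system, and Section \ref{sec:YM} lattice Yang--Mills theory. The theorems are proved in Section \ref{sec:pf}. A counting lemma is deferred to Appendix \ref{sec:app}.

\subsection{Notation}
For an $N\times N$ matrix $A$, write $\tr A=\frac1N\Tr A$, let $\|A\|$ be the operator norm, and let $|A|=(\Tr A^*A)^{1/2}$. In a $C^*$-algebra with trace $\tau$, put $\langle u,v\rangle=\tau(u^*v)$ and $\|u\|_2=\langle u,u\rangle^{1/2}$. For tuples, the Hilbert norms $|\cdot|$ and $\|\cdot\|_2$ are those of the orthogonal sum, and all other norms are summed over the components. Constants $C$ may change between lines. They never depend on $N$, on time or on the volume, and subscripts record further dependence.

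\section{Model and assumptions}\label{sec:model}

Let $\hh=L^2(\R;\R^m)$. On the full Fock space $\bigoplus_{r\ge0}\hh_{\mathbb C}^{\otimes r}$ with vacuum $\Omega$, let $\ell(h)\xi=h\otimes\xi$ and $s(h)=\ell(h)+\ell(h)^*$ for $h\in\hh$. Let $\A$ be the unital $C^*$-algebra generated by these semicircular operators. The vacuum state $\tau$ is a faithful trace on $\A$.

We recall the chaos decomposition from \cite{BS98}. For $a\in\hh_{\mathbb C}^{\otimes r}$ there is a unique $W(a)\in\A$ with $W(a)\Omega=a$. Its adjoint corresponds to the reversed and conjugated tensor. Bo\.zejko's inequality \cite{Boz,BS98} states that $\|W(a)\|\le(r+1)\|a\|$. For $u\in\A$ with $u\Omega=\sum_ra_r$, set
\[
\Pi_Lu:=\sum_{r\le L}W(a_r),\qquad \|u\|_*:=\sum_r(r+1)\|a_r\|,\qquad \|u\|_{(k)}^2:=\sum_r(r+1)^k\|a_r\|^2 .
\]
We say that $u$ has degree at most $L$ if $u=\Pi_Lu$. Degrees are subadditive under products. Bo\.zejko's inequality and the Cauchy--Schwarz inequality give
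\begin{equation}\label{eq:norms}
\|u\|\le\|u\|_*\le C\|u\|_2^{1/2}\|u\|_{(8)}^{1/2},\qquad \|\Pi_Lu\|_*\le(L+1)^{3/2}\|u\|_2 .
\end{equation}

Let $G^N(h)$, $h\in\hh$, be centered jointly Gaussian Hermitian matrices with
\[
\E\big[G^N(h)_{ij}G^N(h')_{kl}\big]=N^{-1}\langle h,h'\rangle\,\delta_{il}\delta_{jk}.
\]
The two-sided processes $S_i$ and $B^N_i$ vanish at time $0$. Their increments over $[r,t]$ are $s(h)$ and $G^N(h)$, where $h$ is the indicator of $[r,t]$ in the $i$-th coordinate. The theorems of \cite{Voi,HT} say that for every finite orthonormal family $(h_j)$, the independent GUE matrices $(G^N(h_j))$ converge strongly to $(s(h_j))$.

The following hypothesis is in force whenever \eqref{eq:matrix} or \eqref{eq:free} is considered.

\medskip
\noindent\textbf{Standing Assumption} (dissipativity)\textbf{:} There is $\kappa>0$ such that, for all $N$ and all $m$-tuples $X,Y$ of Hermitian $N\times N$ matrices,
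\begin{equation}\label{eq:diss}
\sum_{i=1}^m\Tr\big[(X_i-Y_i)(b_i(X)-b_i(Y))\big]\le-\kappa|X-Y|^2 .
\end{equation}

For $b=-\frac12\mathcal DV$, this says exactly that $\Tr V(X)-\kappa|X|^2$ is convex for every $N$.

\begin{Example}
Let $m=2$, take any $\gamma\ge\lambda\ge0$, and put
\[
V=\tfrac12(X_1^2+X_2^2)+\gamma(X_1^2+X_2^2)^2-\lambda[X_1,X_2]^2 .
\]
For a direction $(H_1,H_2)$ let $\Sigma=\sum_{i,j}|X_iH_j|^2$. The second derivative of $\Tr(X_1^2+X_2^2)^2$ is at least $4\Sigma$. That of $-\Tr[X_1,X_2]^2$ is at least $-4|\Tr([X_1,X_2][H_1,H_2])|\ge-4\Sigma$. Hence \eqref{eq:diss} holds with $\kappa=\frac12$, however large the couplings are. One may also add even powers of real linear forms in $X_1,X_2$.
\end{Example}

For $T\in[0,\infty)$, let $X^N_T$ be the value at time $0$ of the solution of $dX=dB^N+b(X)\,dt$ that starts from $0$ at time $-T$. It has the law of $X^N(T)$.

\begin{Proposition}\label{prop:wp}
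Equation \eqref{eq:matrix} has a unique global solution. As $T\to\infty$, $X^N_T$ converges in mean square to a limit $X^N_\infty$, whose law is the unique invariant law. For $b=-\frac12\mathcal DV$ this law is $\mu^N_V$.
\end{Proposition}

\begin{proof}
It\^o's formula and \eqref{eq:diss} exclude explosion and give $\sup_t\E|X^N(t)|^2\le CN$. By \eqref{eq:diss}, the distance between two solutions with the same noise contracts at rate $\kappa$. This gives the convergence, and the existence and uniqueness of the invariant law. In the gradient case the generator $\frac1{2N}\Delta-\frac12\nabla\Tr V\cdot\nabla$ is symmetric with respect to $\mu^N_V$.
\end{proof}

\section{Regularity and exponential ergodicity of the free system}\label{sec:free}

In this section we state the estimates for \eqref{eq:free}. As for matrices, $x_T$ denotes the value at time $0$ of the solution started from $0$ at time $-T$. The dissipativity condition \eqref{eq:diss} says nothing directly about operator norms, so even global existence in $\A$ needs an argument.

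\begin{Theorem}\label{thm:free}
\begin{enumerate}[(a)]
\item Equation \eqref{eq:free} has a unique global norm-continuous solution in the self-adjoint part of $\A^m$, and
\[
\sup_{t\ge0}\|x(t)\|_{(k)}<\infty\qquad\text{for every }k\in\mathbb N .
\]
\item There is $x_\infty\in\A^m$ such that
\[
\|x_T-x_\infty\|\le\|x_T-x_\infty\|_*\le Ce^{-\kappa T/2},\qquad T\ge0 .
\]
The map $T\mapsto x_T$ is continuous on $[0,\infty]$ for the norm $\|\cdot\|_*$.
\end{enumerate}
\end{Theorem}

The proof is in Section \ref{sec:pf-free}.

\section{Uniform-in-time strong convergence}\label{sec:strong}

We now transfer the chaos expansion to matrices. Let $W_N(h_1\otimes\dots\otimes h_r)$ be the entrywise projection of $G^N(h_1)\cdots G^N(h_r)$ onto the $r$-th Wiener chaos, and extend $W_N$ to $\hh_{\mathbb C}^{\otimes r}$ by linearity and continuity. For $u=\sum_rW(a_r)$ of finite degree, define the random matrix
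\[
J_Nu:=\sum_rW_N(a_r).
\]
The map $J_N$ is linear, preserves adjoints, and sends $S(t)$ to $B^N(t)$. It is not multiplicative, but it nearly preserves moments up to a polynomially large degree. From now on
\[
L=L_N:=\lfloor N^{1/100}\rfloor .
\]

\begin{Proposition}\label{prop:wick}
\begin{enumerate}[(a)]
\item If the degrees of $u_1,\dots,u_k\in\A$ sum to at most $n$, and $(n+1)^{12}\le N/2$, then
\[
\big|\E\tr(J_Nu_1\cdots J_Nu_k)-\tau(u_1\cdots u_k)\big|\le\frac{2(n+1)^{24}}{N^2}\prod_{i=1}^k\|u_i\|_* .
\]
\item For all large $N$ and all $u$ of degree at most $L$, we have $\E\|J_Nu\|\le3\|u\|_*$.
\end{enumerate}
\end{Proposition}

The next theorem compares the two systems. The norm in it is not normalized, so it dominates the operator norm.

\begin{Theorem}\label{thm:coupling}
For all large $N$,
\[
\sup_{T\in[0,\infty]}\E\big|X^N_T-J_N\Pi_Lx_T\big|^2\le CN^{-2/3}.
\]
\end{Theorem}

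\begin{Theorem}\label{thm:strong}
For every noncommutative polynomial $P$ and every $\varepsilon>0$,
\[
\lim_{N\to\infty}\sup_{T\in[0,\infty]}\Pb\Big(\big|\|P(X^N_T)\|-\|P(x_T)\|\big|+\big|\tr P(X^N_T)-\tau(P(x_T))\big|>\varepsilon\Big)=0 .
\]
\end{Theorem}

These three results are proved in Section \ref{sec:pf-strong}. Taking $T=\infty$ answers the first question of the introduction.

\begin{Corollary}\label{cor:gibbs}
Let $V$ be a self-adjoint polynomial. Suppose that for some $\kappa>0$ the function $\Tr V(X)-\kappa|X|^2$ is convex for every $N$, and let $X^N$ have law $\mu^N_V$.
\begin{enumerate}[(a)]
\item $X^N$ converges strongly to $x_\infty$.
\item For every self-adjoint polynomial $P$, the spectrum of $P(x_\infty)$ is an interval. The spectrum of $P(X^N)$ converges to it in the Hausdorff distance, in probability.
\end{enumerate}
\end{Corollary}

\begin{proof}
Part (a) combines Proposition \ref{prop:wp} and Theorem \ref{thm:strong}. By polynomial approximation it gives $\|f(P(X^N))\|\to\|f(P(x_\infty))\|$ for continuous $f$, which is the convergence of spectra. For connectedness we argue as in \cite{GS09}. A semicircular element is a continuous function of a Haar unitary, so $\A$ embeds unitally in $C^*_r(\F_\infty)$. This algebra has no nontrivial projections \cite{PV}.
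\end{proof}

The limits of large $N$ and large time can also be taken together, at any relative speed.

\begin{Corollary}
If $T_N\to\infty$, then $X^N(T_N)$ converges strongly to $x_\infty$.
\end{Corollary}

\begin{proof}
Combine Theorems \ref{thm:strong} and \ref{thm:free}(b).
\end{proof}

\section{Lattice Yang--Mills theory}\label{sec:YM}

We turn to the second question. Let $d\ge2$, and let $\F$ be the free group generated by the positively oriented edges of $\Z^d$. Each plaquette $p$ gives a boundary word $w_p\in\F$ of length four. For a finite box $\Lambda$, put $\Sc=\frac12\sum_{p\subset\Lambda}(w_p+w_p^{-1})$. The $U(N)$ lattice Yang--Mills measure is
\[
\mu^N_{\Lambda,\beta}(dU)\propto\exp\big(\beta N\Tr\Sc(U)\big)\prod_{e\subset\Lambda}dU_e ,
\]
where $dU_e$ is Haar measure. For $\beta=0$, the theorem of Collins and Male \cite{CM} says that $(U_e)$ converges strongly to the canonical generators of the reduced $C^*$-algebra $C^*_r(\F)$.

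\begin{Theorem}\label{thm:YM}
Let $|\beta|\le\beta_0:=1/(2000(d-1))$. There are unitaries $u_e\in C^*_r(\F)$, indexed by the edges, with the following properties.
\begin{enumerate}[(a)]
\item For every sequence of boxes $\Lambda_N\uparrow\Z^d$, the family $(U_e)$ with law $\mu^N_{\Lambda_N,\beta}$ converges strongly to $(u_e)$.
\item The unitaries $u_e$ generate $C^*_r(\F)$.
\end{enumerate}
\end{Theorem}

The proof is in Section \ref{sec:pf-YM}.

\begin{Remark}
\begin{enumerate}[(a)]
\item The boxes may grow arbitrarily fast. By a diagonal argument the theorem therefore also holds when an infinite volume limit is taken first. The statement of Corollary \ref{cor:gibbs}(b) carries over with the same proof.
\item Unlike Corollary \ref{cor:gibbs}, this result is perturbative. We do not reach the whole positive curvature range of couplings studied in \cite{SZZ}.
\end{enumerate}
\end{Remark}

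\section{Proofs}\label{sec:pf}

We will repeatedly use an elementary fact. If an absolutely continuous path $z$ in a Hilbert space satisfies $\Re\langle z,z'\rangle\le-\kappa\|z\|^2+f\|z\|$ with $f\ge0$, then
\begin{equation}\label{eq:ode}
\|z(t)\|\le e^{-\kappa t}\|z(0)\|+\int_0^te^{-\kappa(t-r)}f(r)\,dr .
\end{equation}

\subsection{Proofs for Section \ref{sec:free}}\label{sec:pf-free}

Let $\widetilde\A$ be the semicircular $C^*$-algebra over $\hh\oplus\hh$, and identify $\A$ with the subalgebra over $\hh\oplus0$. Let $\widetilde S$ be the free Brownian motion over $0\oplus\hh$. Rotations of $\hh\oplus\hh$ induce a $2\pi$-periodic group of trace-preserving automorphisms $\alpha_\theta$ with
\[
\alpha_\theta S=\cos\theta\,S+\sin\theta\,\widetilde S .
\]
Its generator $\delta$ is a derivation. If $a\in\hh_{\mathbb C}^{\otimes r}$, then $\langle W(a),\alpha_\theta W(a)\rangle=\cos^r\theta\,\|a\|^2$. The function $\cos^r\theta$ is the characteristic function of a sum of $r$ independent signs, whose $2k$-th moment is at least $r^k$. Since $\alpha_\theta$ preserves degrees, every $u\in\A$ with a smooth orbit satisfies
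\begin{equation}\label{eq:sobolev}
\|u\|_{(k)}\le C_k\big(\|u\|_2+\|\delta^ku\|_2\big).
\end{equation}

Apply \eqref{eq:diss} to self-adjoint polynomials in GUE matrices, let $N\to\infty$, and use norm density. This gives
\begin{equation}\label{eq:diss-free}
\langle u-v,b(u)-b(v)\rangle\le-\kappa\|u-v\|_2^2
\end{equation}
for all self-adjoint $u,v\in\widetilde\A^m$.

The function $x-S$ solves an ordinary differential equation with a polynomial right side. So \eqref{eq:free} has a unique solution in $\A^m$ on a maximal interval $[0,t_*)$, and $t_*=\infty$ if the solution stays bounded. Moreover $\alpha_\theta x$ solves the same equation with forcing $\alpha_\theta S$. By smooth dependence on parameters, every $\delta^kx(t)$ exists and is norm-continuous on $[0,t_*)$.

The derivative of $b$ at $x(t)$ is an $m\times m$ matrix $H(t)$ with entries in the algebraic tensor product $\A\otimes\A^{\rm op}$, acting through $(p\otimes q)y=pyq$. It preserves self-adjointness. Differentiating \eqref{eq:diss-free} and separating real and imaginary parts, we obtain
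\begin{equation}\label{eq:H}
\Re\langle y,H(t)y\rangle\le-\kappa\|y\|_2^2,\qquad y\in L^2(\widetilde\A,\tau)^m .
\end{equation}

\begin{Lemma}\label{lem:first}
For all $t<t_*$ and all $i$, we have $\|\delta x_i(t)\|\le\sqrt{2/\kappa}$.
\end{Lemma}

\begin{proof}
For $y\in\widetilde\A$ put $\rho(y)=\sup\{\|yz\|_2: z\in\A,\ \|z\|_2\le1\}$. This seminorm is bounded by $\|y\|$. We first recall the free Khintchine inequality
\begin{equation}\label{eq:khin}
\|y\|\le\rho(y)+\rho(y^*),
\end{equation}
for $y$ in the norm closure of the finite sums $\sum_kp_ks(h_k)q_k$ with $p_k,q_k\in\A$ and $h_k\in0\oplus\hh$. To verify it for such a sum, let $y_+=\sum_kp_k\ell(h_k)q_k$. For $p\in\A$ we have $\ell(h_k)^*p\,\ell(h_l)=\langle h_k,h_l\rangle\tau(p)$. Hence $y_+^*y_+\in\A$. Also $yz\Omega=y_+z\Omega$ for $z\in\A$. As $\tau$ is faithful on $\A$, it follows that $\|y_+\|=\rho(y)$. The same argument gives $\|(y-y_+)^*\|=\rho(y^*)$, and \eqref{eq:khin} follows.

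Next, $\delta x(t)=\widetilde S(t)+\int_0^tH(r)\delta x(r)\,dr$. Let $\Phi(t,r)$ solve $\partial_t\Phi=H(t)\Phi$ with $\Phi(r,r)=1$, in the $m\times m$ matrices over the projective completion of $\A\otimes\A^{\rm op}$. By variation of constants and summation by parts, $\delta x_i(t)$ is the norm limit of the sums
\[
y=\sum_k\sum_{j=1}^m\Phi_{ij}(t,r_k)\big(\widetilde S_j(r_{k+1})-\widetilde S_j(r_k)\big)
\]
along partitions $(r_k)$ of $[0,t]$ with vanishing mesh.

By \eqref{eq:H}, the norm of $\Phi(t,r)$ on $L^2(\widetilde\A,\tau)^m$ is at most $e^{-\kappa(t-r)}$. For a unit vector $h\in0\oplus\hh$, the map $p\otimes q\mapsto p\,s(h)\,q$ embeds $L^2(\A\otimes\A^{\rm op},\tau\otimes\tau)$ isometrically in $L^2(\widetilde\A,\tau)$. It turns left multiplication into the action above, and orthogonal vectors $h$ give orthogonal ranges. Therefore $\Phi(t,r)$ also has norm at most $e^{-\kappa(t-r)}$ as a left multiplier of $L^2(\tau\otimes\tau)^m$. For $z\in\A$ and $\zeta=1\otimes z$, traciality of $\tau\otimes\tau$ now yields
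\begin{align*}
\|yz\|_2^2&=\sum_k(r_{k+1}-r_k)\sum_j\|\zeta\,\Phi_{ij}(t,r_k)\|_2^2\\
&=\sum_k(r_{k+1}-r_k)\,(\tau\otimes\tau)\big(\zeta\,(\Phi\Phi^*)_{ii}(t,r_k)\,\zeta^*\big)
\le\|z\|_2^2\sum_k(r_{k+1}-r_k)e^{-2\kappa(t-r_k)} .
\end{align*}
Thus $\rho(\delta x_i(t))^2\le1/(2\kappa)$. Since $\delta x_i(t)$ is self-adjoint, \eqref{eq:khin} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
(a) We first bound $\|x(t)\|$. Let $o(t)=S(t)-\int_0^to(r)\,dr$. Each $\delta^ko_i(t)$, $k\ge0$, is semicircular with variance at most $\frac12$, so its norm is at most $\sqrt2$. We have
\[
(x-o)'=\big(b(x)-b(o)\big)+b(o)+o .
\]
Hence \eqref{eq:diss-free} and \eqref{eq:ode} give $\|x(t)\|_2\le C$. The compression of $\alpha_{\pi/2}x_i$ to the Fock space over $\hh\oplus0$ is the scalar $\tau(x_i)$, and $\A$ acts faithfully on that space. By Lemma \ref{lem:first},
\[
\|x_i(t)-\tau(x_i(t))\|\le\|x_i(t)-\alpha_{\pi/2}x_i(t)\|\le\tfrac\pi2\sqrt{2/\kappa}.
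\]
Therefore $\|x(t)\|\le C$ and $t_*=\infty$.

Fix $k\ge2$. By the Leibniz rule, $\delta^kb(x)=H\delta^kx+Q_k$, where $Q_k$ is a fixed linear combination of products of the elements $\delta^rx_i$. In each product there are $q\ge2$ differentiated factors, with orders $r_1,\dots,r_q\ge1$ summing to $k$. We claim that for every $\eta>0$,
\begin{equation}\label{eq:subcritical}
\|Q_k(t)\|_2\le\eta\|\delta^kx(t)\|_2+C_{k,\eta}.
\end{equation}

To prove this we use a Littlewood--Paley decomposition for the circle action. Let $(\chi_j)_{j\ge0}$ be a standard smooth dyadic partition of unity, with $\chi_0$ supported in $[-2,2]$ and $\chi_j$ in $\{2^{j-1}\le|n|\le2^{j+1}\}$ for $j\ge1$. Put
\[
x^{[j]}=\sum_{n\in\Z}\chi_j(n)\int_0^{2\pi}e^{-in\theta}\alpha_\theta x\,\frac{d\theta}{2\pi}.
\]
Then $\delta^rx=\sum_j\delta^rx^{[j]}$ in norm. For $r\ge1$, the kernel with Fourier coefficients $n^{r-1}\chi_j(n)$ has $L^1$ norm at most $C_r2^{j(r-1)}$. Together with Lemma \ref{lem:first} and Parseval's identity, this gives
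\[
\|\delta^rx^{[j]}\|\le C_r2^{j(r-1)},\qquad \|\delta^rx^{[j]}\|_2\le C_r2^{jr}\|x^{[j]}\|_2 .
\]
Decompose each differentiated factor in this way. In each resulting term, estimate a factor with the largest index $j$ in $L^2$ and all other factors in operator norm. The powers of $2^j$ add up to at most $k-(q-1)\le k-1$, and there are at most $(j+1)^k$ terms with largest index $j$. Consequently
\[
\|Q_k\|_2\le C_k\sum_{j\ge0}(j+1)^k2^{j(k-1)}\|x^{[j]}\|_2 .
\]
Use $\|x^{[j]}\|_2\le C$ for $j\le j_0$, and $\|x^{[j]}\|_2\le C_k2^{-jk}\|\delta^kx\|_2$ for $j>j_0$. Taking $j_0$ large proves \eqref{eq:subcritical}.

The process $z=\delta^k(x-o)$ satisfies $z(0)=0$ and
\[
z'=Hz+H\delta^ko+\delta^ko+Q_k .
\]
Let $M(t)=\sup_{r\le t}\|\delta^kx(r)\|_2$, which is finite. From \eqref{eq:H}, \eqref{eq:ode}, \eqref{eq:subcritical} and the bound on $\|x\|$, we get $M(t)\le\kappa^{-1}\eta M(t)+C_{k,\eta}$. With $\eta=\kappa/2$ this bounds $M(t)$ uniformly in $t$. Now \eqref{eq:sobolev} gives part (a).

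(b) Time shifts are orthogonal maps of $\hh$, so they preserve all our norms. For $T<T'<\infty$, \eqref{eq:diss-free} therefore gives
\[
\|x_{T'}-x_T\|_2\le e^{-\kappa T}\|x(T'-T)\|_2 .
\]
By \eqref{eq:norms} and part (a), $\|x_{T'}-x_T\|_*\le Ce^{-\kappa T/2}\|x(T'-T)\|_2^{1/2}$. The last factor is bounded, and it tends to zero with $T'-T$. Both assertions follow.
\end{proof}

\subsection{Proofs for Section \ref{sec:strong}}\label{sec:pf-strong}

\begin{proof}[Proof of Proposition \ref{prop:wick}]
(a) By multilinearity we may take $u_i=W(a_i)$ with $a_i\in\hh_{\mathbb C}^{\otimes r_i}$. Divide $\{1,\dots,\sum_ir_i\}$ into consecutive blocks of sizes $r_i$, and call a pairing \emph{admissible} if no pair lies inside a block. The genus $g(\pi)$ of a pairing $\pi$ is that of the orientable surface obtained by gluing the sides of a polygon according to $\pi$. The diagram formula for Wick products and the usual summation over matrix indices give
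\[
\E\tr\big(W_N(a_1)\cdots W_N(a_k)\big)=\sum_{\pi\text{ admissible}}N^{-2g(\pi)}\,c_\pi ,
\]
where $c_\pi$ is the full contraction of $a_1\otimes\dots\otimes a_k$ along $\pi$. The terms of genus zero, which are the noncrossing ones, sum to $\tau(W(a_1)\cdots W(a_k))$; see \cite{BS98,KNPS}.

No tensor is contracted with itself. Contracting the tensors one at a time and using the Cauchy--Schwarz inequality, we get $|c_\pi|\le\prod_i\|a_i\|$. This bound also justifies extending $W_N$ and the formula above from algebraic tensors to all tensors. By Lemma \ref{lem:count}, the terms of positive genus contribute at most
\[
\prod_i(r_i+1)\|a_i\|\ \sum_{g\ge1}\big((n+1)^{24}N^{-2}\big)^g .
\]
The ratio of this series is at most $\frac14$, which proves (a).

(b) Let $p=\lceil\log N\rceil$. For large $N$, part (a) applies to $(u^*u)^p$ with $n=2pL$. Hence
\[
\E\|J_Nu\|^{2p}\le N\,\E\tr\big((J_Nu)^*J_Nu\big)^p\le2N\|u\|_*^{2p},
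\]
and $(2N)^{1/(2p)}\le3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
By a time shift, it suffices for finite $T$ to compare $X^N(t)$ with $Y(t):=J_Ny(t)$, where $y(t):=\Pi_Lx(t)$. The linear map $J_N\Pi_L$ is continuous from $L^2(\A,\tau)$ to the square integrable random matrices. Applying it to \eqref{eq:free} and choosing a continuous version of $Y$, we get
\[
Y(t)=B^N(t)+\int_0^t\big(b(Y(r))-R(r)\big)\,dr,
\]
where
\[
R=R_1+R_2,\qquad R_1=b(J_Ny)-J_Nb(y),\qquad R_2=J_N\big(b(y)-\Pi_Lb(x)\big).
\]
Let $q\ge1$ bound the degrees of the polynomials $b_i$. By Theorem \ref{thm:free}(a), uniformly in time,
\begin{equation}\label{eq:tail}
\|y\|_*\le C,\qquad\|x-\Pi_nx\|\le C_kn^{-k}\quad\text{for all }n,k\ge1 .
\end{equation}

For $R_1$, expand $N^{-1}\E|R_1|^2$ into a bounded number of moments of the matrices $J_Ny_j$ and $J_Nb_i(y)$. Each moment has total degree at most $2qL$ and contains at most two factors $J_Nb_i(y)$. By \eqref{eq:norms}, $\|b(y)\|_*\le CL^{3/2}$. The corresponding free moments add up to $\|b(y)-b(y)\|_2^2=0$. Proposition \ref{prop:wick}(a) therefore gives
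\[
N^{-1}\E|R_1|^2\le CL^{27}N^{-2}.
\]

For $R_2$, note that $b(\Pi_{\lfloor L/q\rfloor}x)$ has degree at most $L$. By \eqref{eq:tail},
\[
\|b(y)-\Pi_Lb(x)\|_2\le\|b(y)-b(x)\|_2+\|b(x)-b(\Pi_{\lfloor L/q\rfloor}x)\|_2\le C_kL^{-k}.
\]
The element on the left has degree at most $qL$. Thus \eqref{eq:norms} and Proposition \ref{prop:wick}(a) give $N^{-1}\E|R_2|^2\le C_kL^{3-2k}$. Taking $k$ large, we conclude that
\[
\sup_{t\ge0}\E|R(t)|^2\le CL^{27}N^{-1}\le CN^{-2/3}.
\]

The noise cancels in $X^N-Y$, which starts from $0$ and has derivative $b(X^N)-b(Y)+R$. By \eqref{eq:diss} and \eqref{eq:ode},
\[
|X^N(t)-Y(t)|\le\int_0^te^{-\kappa(t-r)}|R(r)|\,dr .
\]
Minkowski's inequality gives the result for finite $T$. For $T=\infty$, pass to the limit with $N$ fixed, using Proposition \ref{prop:wp} and Theorem \ref{thm:free}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Call a tuple $u$ \emph{elementary} if there is a finite orthonormal family in $\hh$ such that each $u_i$ is a linear combination of products $s(h_1)\cdots s(h_r)$, $r\ge0$, over distinct members of the family. Such a product equals $W(h_1\otimes\dots\otimes h_r)$, and $J_N$ sends it to $G^N(h_1)\cdots G^N(h_r)$. By \cite{Voi,HT}, $J_Nu$ converges strongly to $u$ for every elementary $u$.

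Step functions vanishing near the diagonals are dense in $L^2((\R\times\{1,\dots,m\})^r)$. So every self-adjoint tuple of finite $\|\cdot\|_*$ norm can be approximated in that norm by self-adjoint elementary tuples.

Fix $\eta\in(0,1)$. By Theorem \ref{thm:free}(b), the set $\{x_T:T\in[0,\infty]\}$ is compact for $\|\cdot\|_*$. Hence there is a finite collection of self-adjoint elementary tuples such that each $x_T$ is within distance $\eta$ of a member $u$. For large $N$, all members have degree at most $L$, so that $\|\Pi_Lx_T-u\|_*\le\eta$. Theorem \ref{thm:coupling} and Proposition \ref{prop:wick}(b) give
\[
\E\|X^N_T-J_Nu\|\le CN^{-1/3}+3\eta,\qquad\|x_T-u\|\le\eta .
\]
Therefore $\|X^N_T-J_Nu\|\le\sqrt\eta$ with probability at least $1-4\sqrt\eta$, for all $T$ and all large $N$. The polynomial $P$ is Lipschitz on bounded sets, and the norms $\|x_T\|$ are bounded. Using strong convergence for the finitely many tuples $u$, we see that the error in the statement is at most $C_P\sqrt\eta$ with probability at least $1-4\sqrt\eta-o(1)$, uniformly in $T$. Letting $\eta\to0$ finishes the proof.
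\end{proof}

\subsection{Proofs for Section \ref{sec:YM}}\label{sec:pf-YM}

Throughout, $|\beta|\le\beta_0$, and $\E_\beta$ and $\Cov_\beta$ refer to $\mu^N_{\Lambda,\beta}$. We give $U(N)$ the Hilbert--Schmidt metric. The gradient $\nabla_eF$ is the matrix for which the derivative of $F$ along $t\mapsto\exp(itH)U_e$ equals $\Tr(H\nabla_eF)$ for all Hermitian $H$. With $\Psi=-\beta N\Tr\Sc$, put
\[
\Lc_e=\Delta_e-\nabla_e\Psi\cdot\nabla_e,\qquad \Lc=\sum_e\Lc_e .
\]
The following covariance estimate is of Helffer--Sj\"ostrand type (cf.\ \cite{Menz}). The center of $U(N)$ is handled as in \cite{MM}.

\begin{Lemma}\label{lem:cov}
For real Lipschitz functions $F$ and $G$, with norms taken in $L^2(\mu^N_{\Lambda,\beta})$,
\[
|\Cov_\beta(F,G)|\le\frac{60}N\Big(\sum_e\|\nabla_eF\|_{L^2}\Big)\max_e\|\nabla_eG\|_{L^2}.
\]
\end{Lemma}

\begin{proof}
An edge lies in at most $2(d-1)$ plaquettes. So the Hessian of $\Psi$ in the single variable $U_e$ has norm at most $2(d-1)|\beta|N\le N/4$. The map $(\theta,U)\mapsto\exp(i\theta/\sqrt N)U$ from $[-\pi/\sqrt N,\pi/\sqrt N]\times SU(N)$ onto $U(N)$ is a local isometry that preserves the uniform measures. Its domain has totally geodesic boundary, and $SU(N)$ has Ricci curvature $N/2$. After adding $N\theta^2/4$ to the pulled back potential, the Bakry--\'Emery criterion gives a spectral gap of at least $N/4$. The added term has oscillation $\pi^2/4$. Hence $-\Lc_e$ has spectral gap at least $\exp(-\pi^2/4)N/4\ge N/48$, whatever the other edge variables are.

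We may assume that $F$ and $G$ are smooth. Solve $-\Lc\phi=G-\E_\beta G$ and put $m_e=\|\nabla_e\phi\|_{L^2}$. The spectral gap gives $\E_\beta(\Lc_e\phi)^2\ge Nm_e^2/48$. For $f\ne e$, two integrations by parts give
\[
\E_\beta[\Lc_e\phi\,\Lc_f\phi]=\E_\beta|\nabla_e\nabla_f\phi|^2+\E_\beta\big[\nabla_e\nabla_f\Psi(\nabla_e\phi,\nabla_f\phi)\big]\ge-|\beta|Nn_{ef}\,m_em_f .
\]
Here $n_{ef}$ counts the plaquettes containing both edges, so $\sum_{f\ne e}n_{ef}\le6(d-1)$. For an edge $e$ maximizing $m_e$, it follows that
\[
m_e\|\nabla_eG\|_{L^2}\ge\E_\beta[\Lc_e\phi\,\Lc\phi]\ge\big(\tfrac1{48}-6(d-1)\beta_0\big)Nm_e^2\ge\tfrac N{60}m_e^2 .
\]
The lemma now follows from $\Cov_\beta(F,G)=\sum_e\E_\beta[\nabla_eF\cdot\nabla_e\phi]$.
\end{proof}

For a word $w\in\F$ of length $|w|$, write $\tau^N_\beta(w)=\E_\beta\tr w(U)$ and $Z(w)=\Tr w(U)-N\tau^N_\beta(w)$. We have $\sum_e|\nabla_e\Tr w|\le|w|\sqrt N$ and $|\nabla_e\Tr\Sc|\le C\sqrt N$. Lemma \ref{lem:cov}, applied to real and imaginary parts, therefore gives
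\begin{equation}\label{eq:fluct}
\E_\beta|Z(w)|^2\le C|w|^2,\qquad|\partial_\beta\tau^N_\beta(w)|=|\Cov_\beta(\tr w,N\Tr\Sc)|\le C|w| .
\end{equation}

We next record the loop equations. Let $w\ne1$ be cyclically reduced. To each of its letters $e^{\epsilon_j}$ attach a cut, placed just before the letter if $\epsilon_j=1$ and just after it if $\epsilon_j=-1$. Let $w^{(j)}$ be the rotation of $w$ that starts at this cut. Then $\nabla_e\Tr w=(D_ew)(U)$, where
\[
D_ew:=i\sum_{j\text{ on the edge }e}\epsilon_jw^{(j)},\qquad (D_ew)^*=D_e(w^{-1}).
\]
Write $j\sim k$ for ordered pairs of distinct letters on the same edge. Their cuts are distinct, because $w$ is cyclically reduced. Let $w_{jk}$ be the arc of $w$ from cut $j$ to cut $k$. For each $j$, these arcs have distinct lengths in $\{1,\dots,|w|-1\}$. Hence
\begin{equation}\label{eq:arcs}
\sum_{j\sim k}4^{|w_{jk}|}\le\tfrac13|w|\,4^{|w|}.
\end{equation}
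An orthonormal basis $(H_a)$ of the Hermitian matrices satisfies $\sum_aH_aAH_a=(\Tr A)I$. It follows that
\begin{equation}\label{eq:loop}
\Lc\Tr w=-N|w|\Tr w-\sum_{j\sim k}\epsilon_j\epsilon_k\Tr w_{jk}\Tr w_{kj}+\beta N\sum_e\Tr(D_e\Sc\,D_ew).
\end{equation}
For a series $a=\sum_wa_ww$ put $[a]=\sum_w|a_w|4^{|w|}$. This norm is submultiplicative, and $[D_e\Sc]\le512(d-1)$. We will use that
\[
\vartheta:=\tfrac23+512(d-1)\beta_0<1 .
\]

\begin{Lemma}\label{lem:traces}
If $\Lambda_N\uparrow\Z^d$, then $\tau^N_\beta(w)$ converges for every $w\in\F$. The limit $\tau_\beta(w)$ does not depend on the boxes.
\end{Lemma}

\begin{proof}
Take expectations in \eqref{eq:loop}, divide by $N^2$, and use \eqref{eq:fluct}. Every pointwise subsequential limit $\sigma$ satisfies
\[
|w|\sigma(w)=-\sum_{j\sim k}\epsilon_j\epsilon_k\sigma(w_{jk})\sigma(w_{kj})+\beta\sum_e\sigma(D_e\Sc\,D_ew),
\]
where $\Sc$ now involves all plaquettes. Also $\sigma$ is invariant under conjugation, $|\sigma|\le1$, and $\sigma(1)=1$. For two such limits let $M=\sup_w4^{-|w|}|\sigma(w)-\sigma'(w)|$, which is finite. The displayed equation and \eqref{eq:arcs} give $M\le\vartheta M$, so $M=0$.
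\end{proof}

\begin{Lemma}\label{lem:field}
There are self-adjoint series $v^N_e(\beta)$, vanishing for $e\not\subset\Lambda$, with the following properties.
\begin{enumerate}[(a)]
\item $[v^N_e(\beta)]\le C$. The map $\beta\mapsto v_e^N(\beta)$ is continuous in this norm, uniformly in $e$, $N$ and $\Lambda$.
\item For every smooth real function $G$,
\[
\Big|\partial_\beta\E_\beta G-\sum_e\E_\beta\Tr\big(v^N_e(\beta)(U)\,\nabla_eG\big)\Big|\le\frac C{\sqrt N}\sum_e\sup|\nabla_eG| .
\]
\item If $\Lambda_N\uparrow\Z^d$, then $[v^N_e(\beta)-v_e(\beta)]\to0$ for each $e$. The limit $v_e(\beta)$ does not depend on the boxes.
\end{enumerate}
\end{Lemma}

\begin{proof}
Define a linear operator on series of nontrivial cyclically reduced words by
\[
Kw=\frac1{|w|}\Big(-2\sum_{j\sim k}\epsilon_j\epsilon_k\tau^N_\beta(w_{kj})\,w_{jk}+\beta\sum_eD_e\Sc\,D_ew\Big),
\]
where each resulting word is cyclically reduced and trivial words are discarded. Below, $\equiv$ denotes equality up to a constant independent of $U$. Then \eqref{eq:loop} reads
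\[
|w|^{-1}\Lc\Tr w\equiv-N\Tr(w-Kw)-|w|^{-1}\sum_{j\sim k}\epsilon_j\epsilon_kZ(w_{jk})Z(w_{kj}).
\]
By \eqref{eq:arcs}, $[Ka]\le\vartheta[a]$. So $\psi=\sum_{n\ge0}K^n\Sc$ converges and solves $\psi-K\psi=\Sc$.

The words in $K^nw_p^{\pm1}$ use only edges within distance $C(n+1)$ of $p$. Therefore, for every edge $e$,
\begin{equation}\label{eq:local}
\sum_{w\text{ using }e}|\psi_w|4^{|w|}\le C\sum_{n\ge0}(n+1)^d\vartheta^n\le C .
\end{equation}
Let $g$ be the self-adjoint part of $\sum_w|w|^{-1}\psi_ww$, and set $v^N_e(\beta)=D_eg$. The bound in (a) follows from \eqref{eq:local}. For fixed $n$, the contribution of $K^n\Sc$ to $v_e^N$ involves boundedly many words of bounded length. Its coefficients are polynomials in $\beta$, in boundedly many values of $\tau^N_\beta$, and in their conjugates. Hence the continuity in (a) follows from \eqref{eq:fluct}, and (c) follows from Lemma \ref{lem:traces}. In both cases the series in \eqref{eq:local} provides the domination.

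For (b), the construction gives $N\Tr\Sc\equiv-\Lc\Tr g-R$, where
\[
R=\Re\sum_w|w|^{-1}\psi_w\sum_{j\sim k}\epsilon_j\epsilon_kZ(w_{jk})Z(w_{kj}).
\]
By \eqref{eq:fluct} and \eqref{eq:local},
\[
\|\nabla_eR\|_{L^2}\le C\sqrt N\sum_{w\text{ using }e}|\psi_w|\,|w|^3\le C\sqrt N .
\]
Integration by parts yields
\[
\partial_\beta\E_\beta G=\Cov_\beta(G,N\Tr\Sc)=\sum_e\E_\beta\Tr\big(v^N_e(\beta)(U)\,\nabla_eG\big)-\Cov_\beta(G,R).
\]
Lemma \ref{lem:cov} bounds the last term as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:YM}]
We take $\beta>0$. The proof for $\beta<0$ is the same with the direction of time reversed. Consider the equation
\begin{equation}\label{eq:flow}
\partial_t\varphi_e=i\,v^N_e(t)(\varphi)\,\varphi_e,\qquad 0\le t\le\beta,
\end{equation}
for a family $\varphi=(\varphi_e)$ in a unital $C^*$-algebra, where the letter $e^{-1}$ is evaluated as $\varphi_e^*$. By Lemma \ref{lem:field}(a), the right side is Lipschitz on the ball of radius $2$ for the norm $\sup_e\|\varphi_e\|$. Since $v^N_e$ is self-adjoint, unitary data remain unitary. So the flow exists forwards and backwards on $[0,\beta]$, and it commutes with unital $*$-homomorphisms. The same holds with $v_e$ in place of $v^N_e$.

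Let $|w|_f$ count the letters of $w$ on the edge $f$, and put
\[
A^N_{ef}(t)=\sum_w|v^N_e(t)_w|\big(|w|_f+\mathbf 1_{\{e=f\}}\big),\qquad\text{so that}\quad\sup_e\sum_fA^N_{ef}(t)\le C .
\]
On unitary families, the right side of \eqref{eq:flow} is $A^N_{ef}(t)$-Lipschitz in $\varphi_f$ for the operator norm. For matrices this also holds for the Hilbert--Schmidt norm. Define $A_{ef}(t)$ from $v_e(t)$ in the same way.

We first compare $\mu^N_{\Lambda,\beta}$ with the image of Haar measure under the flow. Let $\Theta_{t,\beta}$ be the flow of \eqref{eq:flow} on unitary matrices from time $t$ to time $\beta$. For smooth real $F$, let $G_t=F\circ\Theta_{t,\beta}$. By Gr\"onwall's inequality, the $e$-th component of $\Theta_{t,\beta}$ is $M_{ef}$-Lipschitz in $U_f$, for deterministic constants with $\sum_fM_{ef}\le C$. Hence $\sum_f\sup|\nabla_fG_t|\le C\sum_e\sup|\nabla_eF|$. Moreover
\[
\partial_tG_t=-\sum_e\Tr\big(v^N_e(t)(U)\,\nabla_eG_t\big).
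\]
Differentiating $t\mapsto\E_tG_t$ and applying Lemma \ref{lem:field}(b), we get
\begin{equation}\label{eq:compare}
\big|\E_\beta F-\E_0[F\circ\Theta_{0,\beta}]\big|\le\frac C{\sqrt N}\sum_e\sup|\nabla_eF| .
\end{equation}
By convolution on the group, \eqref{eq:compare} extends to Lipschitz $F$.

Next we let $N\to\infty$ in the flow. Let $\varphi^N$ and $\varphi$ be the solutions for $v^N$ and $v$ in the full group $C^*$-algebra $C^*(\F)$, both started from the canonical generators. Put $\varepsilon_e(t)=\limsup_N\|\varphi^N_e(t)-\varphi_e(t)\|\le2$. Lemma \ref{lem:field}(c) and the reverse Fatou lemma give
\[
\varepsilon_e(t)\le\int_0^t\sum_fA_{ef}(r)\,\varepsilon_f(r)\,dr .
\]
Gr\"onwall's inequality for $\sup_e\varepsilon_e$ shows that every $\varepsilon_e$ vanishes. Define $u_e$ as the image of $\varphi_e(\beta)$ in $C^*_r(\F)$.

(a) Let $P$ be a $*$-polynomial in finitely many edges, and let $F(U)=\|P(U)\|$. Then $\sum_e\sup|\nabla_eF|\le C_P$. The matrix $P(\Theta_{0,\beta}(U))$ is the image of $P(\varphi^N(\beta))$ under the representation of $C^*(\F)$ given by $U$, where the edges outside $\Lambda_N$ carry independent Haar unitaries. The elements $P(\varphi^N(\beta))$ converge in $C^*(\F)$ to $P(\varphi(\beta))$, which is a norm limit of polynomials in the generators. By the Collins--Male theorem and bounded convergence,
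\[
\E_0[F\circ\Theta_{0,\beta}]\to\|P(u)\| .
\]
Now \eqref{eq:compare} gives $\E_\beta F\to\|P(u)\|$, and Lemma \ref{lem:cov} shows that $F$ has variance at most $C_P/N$. Thus $\|P(U)\|\to\|P(u)\|$ in probability. The same argument applies to the real and imaginary parts of $\tr P(U)$.

(b) Run the limiting flow backwards from $(u_e)$. It stays in the $C^*$-algebra generated by the $u_e$, and it ends at the canonical generators of $C^*_r(\F)$.
\end{proof}

\appendix
\section{A counting result for pairings}\label{sec:app}

Here we prove the bound used in Proposition \ref{prop:wick}. The reduction of a one-face map to a bounded number of chains is standard; see \cite{CMS}. What matters for us is that the count is polynomial in the block sizes once pairs inside blocks are forbidden.

\begin{Lemma}\label{lem:count}
Divide $\{1,\dots,n\}$ into consecutive blocks of sizes $r_1,\dots,r_k$. The number of admissible pairings of genus $g$ is at most $(n+1)^{24g}\prod_{i=1}^k(r_i+1)$.
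\end{Lemma}

\begin{proof}
First let $g=0$. Call the smaller point of each pair an opener and the larger one a closer. A noncrossing pairing is determined by its openers, and an opener immediately followed by a closer is paired with it. So in an admissible noncrossing pairing, the closers of each block precede its openers. This leaves at most $r_i+1$ choices in the $i$-th block.

Now let $g\ge1$. The glued sides of the polygon form a connected graph with one face, in which the number of edges exceeds the number of vertices by $2g-1$. Delete leaves until none remain. What is left consists of $c$ chains joining $v$ vertices of degree at least three. From $c-v=2g-1$ and $2c\ge3v$ we get $c\le6g-3$.

The boundary of the polygon traverses each chain twice, in opposite directions, and makes complete tours of the deleted trees along the way. Cut the boundary at the start of each traversal. This produces $2c\le12g$ arcs, two for each chain. The points of the two arcs of a chain are paired among themselves, and this pairing is noncrossing when the two arcs are written one after the other.

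List the starting points of the arcs, chain by chain. There are at most $(n+1)^{12g}$ such lists, and a list determines the arcs and how they are matched. The cuts divide the blocks into pieces, and no pair lies inside a piece. By the case $g=0$, the number of pairings with a given list is at most the product over all pieces of their size plus one. Each cut multiplies this product by at most $n+1$. It is therefore at most $(n+1)^{12g}\prod_i(r_i+1)$, which proves the lemma.
\end{proof}

\end{document}
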